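\documentclass[twoside,11pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{algorithm}
\usepackage{fullpage}
\usepackage[round]{natbib}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\up}{^{\uparrow}}
\newcommand{\dn}{^{\downarrow}}

\title{Scheduling Unit Jobs with Precedence Constraints\\ on Any Number of Machines in Subexponential Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the problem of scheduling $n$ jobs of unit length, subject to precedence constraints, on $m$ identical machines. A schedule of minimum makespan is known to be computable in time $2^{o(n)}$ when $m=o(n)$. When $m$ is unrestricted, the best running time of which we are aware is $O(1.997^n)$.

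We show that the problem can be solved in time $2^{o(n)}$ for all $m$. Our method, which we call Banding, merges time slots into a small number of intervals and then assigns each job a short list of candidate times. The resulting problem is sparse enough to be handled by the algorithms behind the recent refutation of the Exponential Time Hypothesis. We obtain a randomised running time of $2^{O(n(\log\log n)^3/\sqrt{\log n})}$ and a deterministic one of $2^{O(n\log\log n/(\log n)^{1/8})}$. The same bounds hold for total completion time and maximum lateness, and in the presence of release dates and deadlines.
\end{abstract}

\section{Introduction} \label{sec:intro}
Scheduling under precedence constraints is among the oldest problems of combinatorial optimisation. In its basic form we are given a set $J$ of $n$ jobs, a strict partial order $\prec$ on $J$, a number of machines $m\le n$ and a horizon $T$. A \emph{schedule} is a map $t:J\to\{1,\ldots,T\}$ such that
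\begin{equation} \label{eq:schedule}
t_u<t_v \ \text{ whenever } u\prec v, \qquad |\{v:t_v=\tau\}|\le m \ \text{ for every slot } \tau.
\end{equation}
The least $T$ for which a schedule exists is the optimal makespan. Computing it is the problem $P\,|\,\mathrm{prec},p_j=1\,|\,C_{\max}$. We shall treat the more general problem of finding a schedule that minimises
\begin{equation} \label{eq:cost}
\sum_{v\in J} f(t_v), \qquad f:\{1,\ldots,T\}\to\{0,\ldots,W\} \text{ non-decreasing},
\end{equation}
or reporting that no schedule exists. Here $W\geq 1$, and $f(\tau)=\tau$ gives the total completion time. Since empty slots can be deleted, we assume that $T\le n$.

Dynamic programming over sets of jobs solves these problems in time $2^{O(n)}$. The question we address is whether $2^{o(n)}$ is possible when $m$ is part of the input. There are two obstacles:
\begin{enumerate}[(i)]
\item If $m$ is proportional to $n$, then guessing the content of a single slot already takes exponential time.
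\item The horizon may also be proportional to $n$. Writing down a schedule directly then takes of order $n\log n$ bits, which is too many for the known subexponential satisfiability algorithms to give a bound of $2^{o(n)}$.
\end{enumerate}
We overcome both and answer the question affirmatively (Theorem~\ref{thm:main}).

\subsection{Related Work}
The makespan problem can be solved in polynomial time on two machines \citep{CG72}. With $m$ part of the input it is NP-hard \citep{Ullman75}, even when $T=3$ \citep{LRK78}.

The work closest to ours is that of \citet{NSW25}. Building on an exchange argument of \citet{DW84}, they minimise the makespan in time $(1+n/m)^{O(\sqrt{nm})}$. This is subexponential when $m=o(n)$. For general $m$ they obtain $O(1.997^n)$. We use their decomposition in the case of few machines, and include a proof because we need it for the objective \eqref{eq:cost}.

Recently \citet{OpenAI26} and \citet{Anthropic26} gave subexponential algorithms for $k$-SAT, refuting the Exponential Time Hypothesis. We rely on the version for sums of products over a ring due to \citet{Gaspers26}, which is stated as Theorem~\ref{thm:ring} below. Consequences have been drawn for many parameterised problems \citep{KPSXZ26} and for Hamiltonicity \citep{ALSX26}. For partial orders, \citet{Tandon26} counts linear extensions in subexponential time. One step of that work replaces a dense set of comparisons by unary bounds and a short list, as we also do, and its techniques have been adapted to other ordering problems \citep{Ordering26}. In our problem a slot may hold many jobs, and its capacity has to be enforced.

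\subsection{Outline of the Idea}
Suppose that $m$ is large. The slots of any schedule can be cut into $O(n/m)$ intervals, or \emph{bands}, each containing at most $m$ jobs in total. Inside a band the jobs do not compete for machines, so each may as well run as early as possible. The schedule is then determined by the band of each job, and only $O(n/m)$ capacity constraints remain.

The time of a job still depends on the bands of all its predecessors. We therefore repeatedly ask whether a job runs before some threshold, which is chosen so that either answer is informative. A negative answer makes half of the remaining predecessors irrelevant. A positive answer forces many predecessors into earlier bands, and so can occur only rarely. At the end, each job has few candidate times and few relevant predecessors.

This approach works best when $n/m$ is small, and the decomposition of \citet{NSW25} works best when $n/m$ is large. The two ranges in which they are subexponential overlap.

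\subsection{Organisation of the Paper}
Section~\ref{sec:motivation} gives an example of the hard regime. Section~\ref{sec:banding} develops Banding, and Section~\ref{sec:few} treats the case of few machines. The running times are stated in Section~\ref{sec:theory}, along with the extension to release dates and deadlines. All proofs are in the appendix. Logarithms are to base 2, and $n$ is taken to be sufficiently large, since bounded instances can be solved by enumeration.

\section{Motivation} \label{sec:motivation}
The following construction is essentially that of \citet{LRK78}. Take a graph with $N$ vertices, $M$ edges and no isolated vertex, and integers $k\le N$ and $e\le M$. Create a job for each vertex and each edge, with every vertex preceding its incident edges. Let $m=N+M+1$. Add three layers of dummy jobs, each layer preceding the next, of sizes
\[
m-k,\qquad m-(N-k+e),\qquad m-(M-e).
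\]
There are $n=3m$ jobs, so a schedule with $T=3$ must fill every slot. The first slot then holds $k$ vertices, and the second holds the other vertices and $e$ edges. Thus a schedule exists exactly when some $k$ vertices span at least $e$ edges.

Here all the difficulty lies in choosing the first slot, so a method that enumerates the contents of slots gains nothing. On the other hand, with only three slots the instance can be encoded by $O(n)$ Boolean variables. A general instance may combine a few crowded slots like these with long stretches of sparsely occupied ones. Banding treats each such stretch as though it were a single slot.

\section{Banding with Many Machines} \label{sec:banding}
In this section each job may have its own non-decreasing cost function $f_v$ with values in $\{0,\ldots,W\}$. The cost of a map $t$ is $\sum_v f_v(t_v)$. We write
\[
q=\lfloor 2n/m\rfloor+1.
\]

\subsection{A Naive Algorithm}
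For $u\preceq v$, let $\ell(u,v)$ be the largest $k$ for which there is a chain $u=u_0\prec\cdots\prec u_k=v$. In particular $\ell(v,v)=0$. Fix a partition of $\{1,\ldots,T\}$ into intervals, called bands, and let $\alpha(\tau)$ be the first slot of the band containing $\tau$. We call $t:J\to\{1,\ldots,T\}$ a \emph{plan} if it sends at most $m$ jobs to each band and
\begin{equation} \label{eq:plan}
\alpha(t_u)+\ell(u,v)\le t_v \qquad\text{for all } u\preceq v.
\end{equation}
Given a plan $t$, define
\begin{equation} \label{eq:tight}
\bar t_v=\max_{u\preceq v}\{\alpha(t_u)+\ell(u,v)\}.
\end{equation}
We call the plan \emph{tight} if $\bar t=t$.

\begin{lem} \label{lem:band}
Every schedule is a plan for some partition into at most $q$ bands. Conversely, if $t$ is a plan, then $\bar t$ is both a schedule and a tight plan, and its cost is at most that of $t$.
\end{lem}

We could therefore try each of the at most $n^q$ partitions and each assignment of jobs to bands, computing the times from \eqref{eq:tight}. This takes about $q^n$ steps. To do better we need a formulation in which the constraints are few and each term of the cost depends on one variable.

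\subsection{An Improved Algorithm}
For a fixed partition, we maintain a lower bound $g_v$ on $t_v$ and an upper bound $h_v$ on $\alpha(t_v)$. The latter is always the first slot of a band. The jobs that might still push $v$ beyond its lower bound are those in
\[
N(v)=\{u\preceq v: h_u+\ell(u,v)>g_v\}.
\]
Algorithm~\ref{alg:branch} branches until all these sets are small. It has an integer parameter $D$ with $q\le D\le n$. As in the sparsification lemma of \citet{IPZ01}, the search tree is small because one of the two branches can be taken only rarely.

\begin{algorithm}
\caption{Candidate times for a fixed partition into bands} \label{alg:branch}
Start with $g_v=1$ and with $h_v$ equal to the first slot of the last band, for every $v$.
\begin{enumerate}
\item If $|N(v)|<2D$ for all $v$, output $(g,h)$ and end this branch.
\item Otherwise take the first $v$ with $|N(v)|\ge 2D$. Let $\theta$ be the $\lceil |N(v)|/2\rceil$th largest of the numbers $h_u+\ell(u,v)$, $u\in N(v)$, counted with multiplicity.
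\item Explore both of the following branches, returning to step 1 in each.
\begin{enumerate}[(a)]
\item (The case $t_v\ge\theta$.) Set $g_v=\theta$.
\item (The case $t_v<\theta$.) For every $u\in N(v)$ with $h_u+\ell(u,v)\ge\theta$, move $h_u$ to the first slot of the preceding band. Omit this branch if some such $h_u$ equals 1.
\end{enumerate}
\end{enumerate}
\end{algorithm}

For an output $(g,h)$, let $\Lambda_v$ consist of those slots $\tau$ with $g_v\le\tau\le T$ and $\alpha(\tau)\le h_v$ that belong to
\[
\{g_v\}\cup\{\beta+\ell(u,v): u\in N(v),\ \beta \text{ the first slot of a band}\}.
\]
Then $|\Lambda_v|\le 2Dq$. A \emph{candidate} of this output is a map $t\in\prod_v\Lambda_v$ such that
\begin{equation} \label{eq:sparse}
\alpha(t_u)+\ell(u,v)\le t_v\qquad\text{for all } v\in J,\ u\in N(v)\setminus\{v\}.
\end{equation}
There are at most $2Dn$ constraints in \eqref{eq:sparse}.

\begin{lem} \label{lem:branch}
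The search tree of Algorithm~\ref{alg:branch} has at most $2^{O((nq/D)\log(D\log n))}n^{O(1)}$ nodes. Every candidate satisfies \eqref{eq:plan}, and every tight plan is a candidate of some output.
\end{lem}

We record the cost and the loads of the bands in a generating function. Let $\nu$ be the least integer with $2^\nu>(2Dq)^n$, and work in the ring
\[
\mathcal R=(\Z/2^\nu\Z)[y,z_1,\ldots,z_q]\big/\big(y^{nW+1},z_1^{m+1},\ldots,z_q^{m+1}\big).
\]
Writing $i(\tau)$ for the index of the band containing $\tau$, put
\begin{equation} \label{eq:Z}
Z=\sum_{\text{candidates } t}\ \prod_{v\in J} y^{f_v(t_v)}z_{i(t_v)}\in\mathcal R.
\end{equation}
A candidate that overloads a band contributes zero. The others are plans, and they are counted exactly since there are fewer than $2^\nu$ of them. Hence the lowest power of $y$ in $Z$ is the least cost of a plan among the candidates, and $Z=0$ if there is no such plan.

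\subsection{Evaluating the Generating Function}
An instance of \emph{Ring CSP} consists of variables with finite domains and \emph{factors}, each a function of some of the variables with values in a commutative ring. Its partition function is the sum, over all assignments, of the product of the factors. The \emph{width} of a factor is the sum of the logarithms of the domain sizes of its variables. Ring operations and evaluations of factors count as single operations. The following is the only substantial result that we use without proof.

\begin{thm}[{\citealp[Theorem 27]{Gaspers26}}] \label{thm:ring}
Suppose that the widths of the factors are at most $B$ and sum to $L$. Then the partition function can be computed deterministically with $2^{O(L/\sqrt{\log(2+L/B)})}$ operations, in addition to those needed to read the input. The constant does not depend on the ring.
\end{thm}

The exponent is increasing in both $L$ and $B$, so upper bounds may be substituted for them.

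Let $\kappa$ be an integer with $1\le\kappa\le\sqrt{\log n}$, and let $1\le\Delta\le2^\kappa$. A \emph{$(\kappa,\Delta)$-system} has $n$ variables with domains of size at most $2^\kappa$, and at most $\Delta n$ constraints. Each constraint forbids certain pairs of values of two distinct variables. Given weights $w_v(\sigma)$ in a commutative ring, the \emph{value} of the system is the sum of $\prod_v w_v(x_v)$ over the assignments $x$ that satisfy all constraints. Thus \eqref{eq:Z} is the value of a system with $\Delta=2D$ and $\kappa=\lceil\log(2Dq)\rceil$, provided this $\kappa$ is in the permitted range.

\begin{lem} \label{lem:eval}
The value of a $(\kappa,\Delta)$-system can be computed
\begin{enumerate}[(i)]
\item deterministically, with $2^{O(n\Delta\kappa/\sqrt{\log n})}$ operations;
\item by a randomised algorithm, with $2^{O(n\kappa^3/\sqrt{\log n})}$ operations. With probability at least $1-2^{-5n}$, its random choices give the correct answer for all weights simultaneously.
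\end{enumerate}
\end{lem}

For (ii) we take nested random samples of the constraints. An assignment that satisfies one sample violates few constraints of the next, an observation familiar from \citet{Clarkson95}. These few violations can be removed by a truncated inclusion--exclusion. Bounds of a similar form for formulas of fixed width appear in \citet{OpenAI26}, \citet{Anthropic26} and \citet{Gaspers26}. We prove the version that we need, with growing domains and arbitrary weights.

\section{Few Machines} \label{sec:few}
We now return to the common cost function $f$ of \eqref{eq:cost}. The argument of this section is that of \citet{NSW25}, carried over from the makespan to \eqref{eq:cost}.

For a partially ordered set $X$, let $\max X$ be the set of its maximal elements. Let $\opt(X,a,b)$ be the least cost of scheduling $X$ in the slots $a,\ldots,b$. This is 0 if $X$ is empty and $\infty$ if there is no schedule. It depends on $X$ only up to isomorphism. For a set of jobs $S$ write
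\[
S\up=\{v: u\prec v\text{ for some }u\in S\},\qquad S\dn=\{u: u\preceq v\text{ for some }v\in S\}.
\]
An antichain $S\subseteq X$ splits the other jobs into
\[
X_S^+=\big((S\up\cap X)\cup\max X\big)\setminus S,\qquad X_S^-=X\setminus(S\cup X_S^+).
\]

\begin{lem} \label{lem:split}
If $X\neq\emptyset$, then
\begin{equation} \label{eq:rec}
\opt(X,a,b)=\min_{\tau,S}\big\{\opt(X_S^-,a,\tau-1)+|S|f(\tau)+\opt(X_S^+,\tau+1,b)\big\},
\end{equation}
where $a\le\tau\le b$ and $S$ ranges over the antichains of $X$ of size at most $m$.
\end{lem}

We evaluate \eqref{eq:rec} recursively and store the answers. The proof of Theorem~\ref{thm:few} describes a representation under which few distinct subproblems arise.

\section{Theoretical Properties} \label{sec:theory}
In the statements below, solving an instance means returning an optimal schedule or reporting that there is no schedule. Randomised algorithms may err with probability at most $2^{-n}$.

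\subsection{The Two Regimes}
\begin{thm} \label{thm:many}
Let each job have its own non-decreasing cost function with values in $\{0,\ldots,W\}$, and let $q=\lfloor 2n/m\rfloor+1$.
\begin{enumerate}[(i)]
\item If $q\le\sqrt{\log n}$, the instance can be solved deterministically in time
\[
2^{O(n\sqrt q\,\log\log n/(\log n)^{1/4})}\,W^{O(1)}.
\]
\item If $\log q\le\frac14\sqrt{\log n}$, it can be solved by a randomised algorithm in time
\[
2^{O(n\log^3(q\log n)/\sqrt{\log n})}\,W^{O(1)}.
\]
\end{enumerate}
\end{thm}

For example, total weighted completion time and total weighted tardiness, with polynomially bounded integer weights, can be minimised in time $2^{o(n)}$ whenever $\log(n/m)=o((\log n)^{1/6})$.

\begin{thm} \label{thm:few}
For every $m\le n$, the problem \eqref{eq:schedule}--\eqref{eq:cost} can be solved deterministically in time $2^{O(\sqrt{nm}\,\log(2n/m))}(\log 2W)^{O(1)}$.
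\end{thm}

\subsection{Statement of the Main Result}
\begin{thm} \label{thm:main}
For any number of machines, the problem \eqref{eq:schedule}--\eqref{eq:cost} can be solved by a randomised algorithm in time
\[
2^{O(n(\log\log n)^3/\sqrt{\log n})}\,W^{O(1)},
\]
and deterministically in time $2^{O(n\log\log n/(\log n)^{1/8})}\,W^{O(1)}$. In particular, both $P\,|\,\mathrm{prec},p_j=1\,|\,C_{\max}$ and $P\,|\,\mathrm{prec},p_j=1\,|\,\sum C_j$ can be solved deterministically in time $2^{o(n)}$.
\end{thm}

The result extends to time windows, for which the horizon need no longer be at most $n$.

\begin{cor} \label{cor:windows}
Suppose in addition that each job must satisfy $r_v\le t_v\le d_v$, where $r_v$ and $d_v$ are positive integers given in binary. Let $f$ be a non-decreasing integer-valued function, computable in polynomial time, with $f(\tau+n)-f(\tau)\le W$ for all $\tau$. Then the bounds of Theorem~\ref{thm:main} hold up to a factor polynomial in the length of the input. They also hold, with $W=1$, for minimising the makespan or the maximum lateness under these constraints.
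\end{cor}

\section{Discussion} \label{sec:discussion}
For unit jobs, a large number of machines rules out enumerating the contents of a slot, but it also means that few capacity constraints matter. Banding uses the second fact to obtain a sparse constraint system. The resulting exponent is within a power of $\log\log n$ of the one known for 3-SAT with $n$ variables. Our bounds are asymptotic, and we make no claim about practical performance.

Several questions remain. The samples in Lemma~\ref{lem:eval}(ii) are our only use of randomness, so constructing them deterministically would close the gap between the two bounds of Theorem~\ref{thm:main}. The exchange in Lemma~\ref{lem:split} needs all jobs to share a cost function, so we do not cover weighted objectives on few machines. It would also be interesting to allow the number of machines to vary over time, in which case both regimes can occur within one instance.

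\appendix

\section{Proofs for Section~\ref{sec:banding} and Proof of Theorem~\ref{thm:many}}

\paragraph{Proof of Lemma~\ref{lem:band}.}
Let $t$ be a schedule. Form bands from left to right, extending each for as long as it contains at most $m$ jobs. This is possible since no single slot contains more than $m$ jobs. Any two consecutive bands together contain more than $m$ jobs. If there are $k$ bands, it follows that $\lfloor k/2\rfloor<n/m$, and so $k\le q$. For $u\preceq v$ we have $t_v\ge t_u+\ell(u,v)\ge\alpha(t_u)+\ell(u,v)$, so $t$ is a plan.

Now let $t$ be any plan. Taking $u=v$ in \eqref{eq:tight} and using \eqref{eq:plan} gives
\[
\alpha(t_v)\le\bar t_v\le t_v.
\]
Thus the cost does not increase and every job stays in its band. In particular, $\bar t$ sends at most $m$ jobs to any band, and hence to any slot. As $\alpha(\bar t_u)=\alpha(t_u)$ for all $u$, we see from \eqref{eq:tight} that $\bar t$ is a tight plan. Finally, let $u\prec v$ and let $u'\preceq u$ attain the maximum defining $\bar t_u$. Then
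\[
\bar t_v\ge\alpha(t_{u'})+\ell(u',v)\ge\alpha(t_{u'})+\ell(u',u)+1=\bar t_u+1,
\]
so $\bar t$ is a schedule. \qed

\paragraph{Proof of Lemma~\ref{lem:branch}.}
Along any path of the search tree, each $g_v$ is non-decreasing and each $h_v$ is non-increasing. Hence the sets $N(v)$ can only shrink.

After a step (a) at $v$, the set $N(v)$ retains only those $u$ with $h_u+\ell(u,v)>\theta$, so its size is at least halved. A path therefore has at most $n\lceil\log n\rceil$ steps of type (a).

A step (b) moves at least $D$ of the $h_u$ back by one band. Each $h_u$ can move at most $q-1$ times, so a path has at most $k=\lceil nq/D\rceil$ steps of type (b).

Every node is thus specified by a binary word of length at most $H=n\lceil\log n\rceil+k$ with at most $k$ ones. The number of such words is at most $(H+1)(eH/k)^k$. Since $H/k\le D\lceil\log n\rceil+1$, this gives the stated bound.

Let $t$ be a candidate of an output $(g,h)$, and let $u\preceq v$. If $u=v$ then \eqref{eq:plan} is trivial, and if $u\in N(v)\setminus\{v\}$ it is part of \eqref{eq:sparse}. Otherwise
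\[
\alpha(t_u)+\ell(u,v)\le h_u+\ell(u,v)\le g_v\le t_v.
\]

Finally, let $t$ be a tight plan. Follow branch (a) when $t_v\ge\theta$ and branch (b) otherwise. We claim that $g_u\le t_u$ and $\alpha(t_u)\le h_u$ for all $u$ throughout. This holds initially and is clearly preserved by (a). In case (b), each $u$ whose bound is moved satisfies
\[
\alpha(t_u)+\ell(u,v)\le t_v<\theta\le h_u+\ell(u,v).
\]
So $\alpha(t_u)<h_u$, which shows that the branch is not omitted and that the claim is preserved.

At the output reached in this way, consider any job $v$. If $t_v=g_v$ then $t_v\in\Lambda_v$. If $t_v>g_v$, tightness gives $u\preceq v$ with $t_v=\alpha(t_u)+\ell(u,v)$. Then $h_u+\ell(u,v)>g_v$, so $u\in N(v)$ and again $t_v\in\Lambda_v$. As \eqref{eq:sparse} follows from \eqref{eq:plan}, $t$ is a candidate. \qed

\paragraph{Proof of Lemma~\ref{lem:eval}.}
For (i), use one factor for each weight function and one indicator factor for each constraint. Theorem~\ref{thm:ring} then applies with $L=(2\Delta+1)n\kappa$ and $B=2\kappa$, and $L/B\ge n$. We prove (ii) in four steps.

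\emph{Step 1: variables of high degree.} At most $2^{\kappa+1}n^{5/6}$ variables occur in more than $n^{1/6}$ constraints. We sum over their values explicitly, which gives at most $2^{n^{6/7}}$ cases. In each case, the constraints and weights involving these variables are absorbed into the other weights and a scalar. The set $E$ of remaining constraints is the same in all cases. From now on there are at most $n$ variables, each in at most $n^{1/6}$ constraints.

\emph{Step 2: nested samples.} Put $E_\kappa=E$. For $i=\kappa,\ldots,1$, form $E_{i-1}$ by keeping each member of $E_i$ independently with probability $1/2$. Let $V_i(x)$ be the set of constraints in $E_i$ violated by the assignment $x$, and let $b=(\kappa+6)n$. Let $\Omega$ be the event that $|E_0|\le b$ and that, for all $x$ and all $i\ge1$,
\[
V_{i-1}(x)=\emptyset\quad\text{implies}\quad |V_i(x)|\le b.
\]
Condition on $E_i$. An assignment with $|V_i(x)|>b$ has $V_{i-1}(x)=\emptyset$ with probability less than $2^{-b}$. There are at most $2^{\kappa n}$ assignments, so the implication fails for a given $i$ with probability at most $2^{-6n}$. Also $|E_0|$ is binomial with mean at most $n$, so by the Chernoff bound it exceeds $6n$ with probability at most $(e/6)^{6n}\le2^{-6n}$. Thus
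\[
\mathbb P(\Omega)\ge1-(\kappa+1)2^{-6n}\ge1-2^{-5n}.
\]
The event $\Omega$ does not involve the weights. We claim that on $\Omega$, for every $x$,
\begin{equation} \label{eq:ie}
\mathbf 1\{x\text{ satisfies }E\}=\prod_{i=0}^{\kappa}\ \sum_{\substack{F_i\subseteq V_i(x)\\ |F_i|\le b}}(-1)^{|F_i|}.
\end{equation}
If $x$ satisfies $E$, each sum equals 1. Otherwise take the least $i$ with $V_i(x)\ne\emptyset$. Then $|V_i(x)|\le b$, so the $i$th sum runs over all subsets of a non-empty set and vanishes. This proves \eqref{eq:ie}.

\emph{Step 3: the Ring CSP instances.} Divide the variables into $K\le\lceil n^{1/3}\rceil$ groups, each of size at most $\lceil n^{2/3}\rceil$. Order the two variables of each constraint arbitrarily. Let $E^{ac}$ be the set of constraints with first variable in group $a$ and second variable in group $c$, where $a=c$ is allowed.

Multiply \eqref{eq:ie} by $\prod_vw_v(x_v)$, expand the product and sum over $x$. Classify the resulting terms by the numbers $b_{iac}=|F_i\cap E^{ac}|$, which satisfy $\sum_{a,c}b_{iac}\le b$ for each $i$. There are at most $(b+1)^{(\kappa+1)K^2}\le2^{n^{6/7}}$ classes, and the sign is constant on each. It remains to compute the unsigned sum for a fixed class.

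Introduce a variable $X_a$ ranging over the assignments to group $a$. For each $(i,a,c)$, introduce a variable $Y_{iac}$. A value of $Y_{iac}$ specifies a set of $b_{iac}$ constraints from $E_i\cap E^{ac}$, together with a forbidden pair of values for each of them. If some domain is empty, the class contributes zero.

There is one factor for each group $a$. Its variables are $X_a$ and all the $Y_{iac}$ and $Y_{ica}$. It equals the product of the weights of the values in $X_a$, provided that every value these $Y$ variables specify for a member of group $a$ agrees with $X_a$. Otherwise it equals zero.

For a given $x$, the values of $Y_{iac}$ that agree with $x$ correspond bijectively to the subsets of $V_i(x)\cap E^{ac}$ of size $b_{iac}$. The partition function is therefore the required unsigned sum.

\emph{Step 4: the widths.} Put $R=2^{3\kappa}$, so that $4^\kappa|E|\le nR$. The binomial theorem gives $\binom Nj\le(1+1/R)^NR^j$ for all $N$ and $j$. Hence, for each $i$, the product over $(a,c)$ of the domain sizes of the $Y_{iac}$ is at most
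\[
\prod_{a,c}\binom{4^\kappa|E^{ac}|}{b_{iac}}\le\binom{4^\kappa|E|}{\sum_{a,c}b_{iac}}\le e^nR^b.
\]
Each $Y_{iac}$ occurs in at most two factors, so the total width is at most
\[
L=n\kappa+2(\kappa+1)(2n+3\kappa b)=O(n\kappa^3).
\]
The domain of $Y_{iac}$ also has size at most $(4^\kappa+1)^{|E^{ac}|}$. By Step 1, each group meets $O(n^{5/6})$ constraints. Every factor therefore has width $O(\kappa^2n^{5/6})$, which is at most $B=n^{6/7}$, and can be tabulated with $2^{O(B)}$ operations.

Since $L/B\ge n^{1/7}$, Theorem~\ref{thm:ring} uses $2^{O(n\kappa^3/\sqrt{\log n})}$ operations. The enumerations in Steps 1 and 3 are absorbed by this bound. \qed

\paragraph{Proof of Theorem~\ref{thm:many}.}
For each partition into at most $q$ bands, run Algorithm~\ref{alg:branch}, and for each output compute \eqref{eq:Z} by Lemma~\ref{lem:eval}.

Suppose that a schedule exists. By Lemma~\ref{lem:band}, some optimal schedule is a tight plan for one of the partitions, and by Lemma~\ref{lem:branch} it is a candidate of some output. Conversely, any candidate that contributes to \eqref{eq:Z} is a plan, and so yields a schedule of no greater cost. Hence the lowest power of $y$ found is the optimal cost, and all the sums vanish exactly when there is no schedule.

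To recover a schedule, take an output attaining the optimum. For each job in turn, set the weights of all but one of its candidate times to zero, choosing a time for which the lowest power of $y$ is unchanged. This takes polynomially many further evaluations and gives a plan $t$ of optimal cost. We return $\bar t$.

There are at most $n^q$ partitions, and an operation in $\mathcal R$ takes time $n^{O(q)}W^{O(1)}$. In both cases $q=n^{o(1)}$, so the factors $n^{O(q)}$ are absorbed by the claimed bounds. Recall that $\Delta=2D$ and $\kappa=\lceil\log(2Dq)\rceil$.

For (i), take $D=\lceil\sqrt q\,(\log n)^{1/4}\rceil$, which is at least $q$. Then $\kappa=O(\log\log n)$. The exponents in Lemma~\ref{lem:branch} and Lemma~\ref{lem:eval}(i) are both $O(n\sqrt q\,\log\log n/(\log n)^{1/4})$.

For (ii), take $D=q\lceil\log n\rceil$. Then
\[
\kappa=2\log q+\log\log n+O(1)\le\sqrt{\log n}.
\]
The exponent in Lemma~\ref{lem:branch} is $O(n\kappa/\log n)$, and that in Lemma~\ref{lem:eval}(ii) is $O(n\kappa^3/\sqrt{\log n})$. There are $2^{o(n)}$ systems in all, so the total error probability is at most $2^{o(n)}2^{-5n}\le2^{-n}$. \qed

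\section{Proofs of Lemma~\ref{lem:split} and Theorem~\ref{thm:few}}

\paragraph{Proof of Lemma~\ref{lem:split}.}
Let $S$ be an antichain of $X$. Suppose that $u\in S\cup X_S^+$ and $u\prec v$ with $v\in X$. Then $u$ is not maximal, so $u\in S\cup S\up$ and hence $v\in S\up$. As $S$ is an antichain, $v\notin S$. We have shown that
\begin{equation} \label{eq:closed}
u\in S\cup X_S^+,\ \ u\prec v,\ \ v\in X\quad\Longrightarrow\quad v\in S\up\cap X\subseteq X_S^+.
\end{equation}
So we may schedule $X_S^-$ before slot $\tau$, put $S$ in slot $\tau$, and schedule $X_S^+$ afterwards. This shows that the left side of \eqref{eq:rec} is at most the right side.

For the reverse inequality, suppose that a schedule exists. Among the optimal ones, choose $t$ to maximise $\sum_{v\in\max X}t_v$. Let $\tau$ be the first slot containing a job $z\in\max X$, and let $S$ be the set of jobs in that slot. Then $S$ is an antichain of size at most $m$, and every job of $X_S^+$ runs after $\tau$. It suffices to show that no job of $X_S^-$ does.

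Suppose otherwise, and take $v\in X_S^-$ with $t_v>\tau$ and $t_v$ as small as possible. By \eqref{eq:closed}, every predecessor of $v$ lies in $X_S^-$. By the choice of $v$, and because $X_S^-$ is disjoint from $S$, all these predecessors run before $\tau$. Since $z$ has no successor, exchanging the slots of $v$ and $z$ gives a schedule. The number of jobs in each slot is unchanged, and so is the cost. However, $v\notin\max X$, so the sum of the times of the maximal jobs has increased. This is a contradiction. \qed

\paragraph{Proof of Theorem~\ref{thm:few}.}
Introduce a symbol $\bot$ with $\bot\up=J$. A \emph{state} is a triple $(A,B,j)$, where $A$ is either $\bot$ or a set of at most $m$ jobs, $B$ is an antichain of $J$, and $0\le j\le n$. It represents the set $Y=A\up\cap B\dn$ together with $j$ additional jobs that are comparable to nothing. The initial state is $(\bot,\max J,0)$.

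We first check that the recursion \eqref{eq:rec} can be carried out on states. Let $(A,B,j)$ represent $X$, and let $S$ be an antichain of $X$. Up to isomorphism, $S$ is specified by $S_0=S\cap Y$ and by $|S|$.

By \eqref{eq:closed}, the jobs of $X_S^+$ outside $S\up$ have no predecessor in $X_S^+$. They are also maximal, and so are isolated in $X_S^+$. Since $S_0\subseteq A\up$ we have $S_0\up\subseteq A\up$, and hence $S\up\cap X=S_0\up\cap B\dn$. Thus $X_S^+$ is represented by $(S_0,B,j')$, where $j'=|X_S^+|-|S_0\up\cap B\dn|$.

The other part is $X_S^-=Y\setminus(S_0\cup S_0\up\cup\max Y)$. Put
\[
B'=\Phi(A,B,S_0):=\max X_S^-.
\]
Clearly $X_S^-\subseteq A\up\cap (B')\dn$. Conversely, $A\up\cap (B')\dn\subseteq Y$, and $X_S^-$ is closed downwards in $Y$ by \eqref{eq:closed}. So $X_S^-=A\up\cap (B')\dn$, which is represented by $(A,B',0)$.

Next we count the antichains $B$ that can occur. Along a path of the recursion, let $B_0=\max J,B_1,B_2,\ldots$ be the successive antichains, each obtained from the last by an application of $\Phi$. No member of $B_{i+1}$ is maximal in the relevant set $Y\subseteq B_i\dn$, so each lies strictly below a member of $B_i$. As $B_i$ is an antichain,
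\[
B_{i+1}\dn\subseteq B_i\dn\setminus B_i.
\]
The $B_i$ are therefore pairwise disjoint. With $\lambda=\lceil\sqrt{nm}\,\rceil\le n$, at most $n/\lambda$ of them have more than $\lambda$ members. It follows that every $B$ that occurs is obtained, by at most $n/\lambda$ applications of $\Phi$, either from $B_0$ or from a set of size at most $\lambda$.

For $1\le k\le n$ let $M_k=1+\sum_{i\le k}\binom ni$, so that $M_k\le1+(en/k)^k$. An application of $\Phi$ is specified by the pair $(A,S_0)$. The number of antichains that occur is thus at most
\[
M_\lambda\,(1+n/\lambda)\,M_m^{2n/\lambda}.
\]
For each of them there are at most $M_m^2n^{O(1)}$ choices of $A$, $j$, $a$, $b$, $\tau$, $S_0$ and $|S|$. We have $m\le\lambda\le2\sqrt{nm}$ and $mn/\lambda\le\sqrt{nm}$, so the product of these counts is $2^{O(\sqrt{nm}\,\log(2n/m))}$.

With the answers kept in a search tree, each choice takes time polynomial in $n$ and $\log 2W$. An optimal schedule is recovered by following the minimising choices. \qed

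\section{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:windows}}

\paragraph{Proof of Theorem~\ref{thm:main}.}
Let $x=n/m$. The exponent in Theorem~\ref{thm:few} is $O(nx^{-1/2}\log 2x)$, and $x^{-1/2}\log2x$ is decreasing for $x\ge4$.

For the randomised bound, use Theorem~\ref{thm:few} if $x\ge\log n$. The exponent is then $O(n\log\log n/\sqrt{\log n})$. Otherwise $q\le2\log n+1$, and Theorem~\ref{thm:many}(ii) gives the exponent $O(n(\log\log n)^3/\sqrt{\log n})$.

For the deterministic bound, use Theorem~\ref{thm:few} if $x\ge(\log n)^{1/4}$. Otherwise $q\le2(\log n)^{1/4}+1$, and we use Theorem~\ref{thm:many}(i). In either case the exponent is $O(n\log\log n/(\log n)^{1/8})$.

For the makespan, take $f=0$ and try $T=1,\ldots,n$. For the total completion time, take $T=n$ and $f(\tau)=\tau$. \qed

\paragraph{Proof of Corollary~\ref{cor:windows}.}
By raising release dates in topological order, we may assume that $r_u<r_v$ whenever $u\prec v$. This does not change the set of feasible schedules. If now $r_v>d_v$ for some $v$, there is no schedule.

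Suppose that a schedule exists, and among the optimal ones choose $t$ to minimise $\sum_vt_v$. We claim that if slot $\tau$ is empty and $t_v>\tau$, then $r_v>\tau$. If not, take a counterexample $v$ for this $\tau$ with $t_v$ least. Every predecessor $u$ of $v$ has $r_u<\tau$ and $t_u<t_v$, and so must run before $\tau$. We could then move $v$ to slot $\tau$, contrary to the choice of $t$.

Let $[a,b]$ be a maximal interval of non-empty slots. By the claim, the jobs that run in it are exactly those of $J_{ab}=\{v:a\le r_v\le b\}$. Moreover $a$ is a release date and $b-a<n$, so there are at most $n^2$ possible intervals.

Conversely, take disjoint intervals of this kind that cover all the release dates, and schedule each $J_{ab}$ feasibly within $[a,b]$. The union is a feasible schedule, because $u\prec v$ implies $r_u<r_v$. It is therefore enough to solve the problem for each of the $n^2$ intervals. The best combination is then found by a shortest path computation.

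For a given interval, add one machine and a chain of new jobs $c_a\prec\cdots\prec c_b$. For $v\in J_{ab}$, add the relation $c_{r_v-1}\prec v$ if $r_v>a$, and the relation $v\prec c_{d_v+1}$ if $d_v<b$. Any schedule within $[a,b]$ must put $c_\tau$ in slot $\tau$. This leaves $m$ places in each slot, and the new relations then say exactly that $r_v\le t_v\le d_v$. If the relations contain a cycle, the interval is infeasible. Otherwise their transitive closure is a partial order on at most $2n$ jobs, and the horizon is at most the number of jobs. The chain contributes a known constant to the cost, and $f-f(a)$ takes values in $\{0,\ldots,W\}$ on $[a,b]$. So Theorem~\ref{thm:main} applies.

The makespan and the maximum lateness are found by binary search, since a bound on either amounts to a set of deadlines. These tests use $f=0$. In the randomised case we repeat each call polynomially many times, check the schedules returned and keep the best. This makes the overall error probability at most $2^{-n}$. \qed

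\end{document}
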